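# Zone-boundary magnons of the 2D quantum antiferromagnet at large spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ground-state dynamical structure factor of the nearest-neighbour Heisenberg antiferromagnet on the infinite square lattice is studied rigorously at large spin $S$, with no field or anisotropy. Away from the Goldstone points, all but a vanishing fraction of the intensity is proved to lie within $4JS^{-1-\delta}$ of the second-order spin-wave dispersion, for some $\delta>0$. The magnon line is therefore narrower than the correction of order $J/S$ that bends the zone boundary. With published values of the integral for that correction, the line lies lower at $(\pi,0)$ than at $(\pi/2,\pi/2)$ by $0.0167J/S$ to leading order.

---

Linear spin-wave (SW) theory gives the square-lattice antiferromagnet $H=J\sum_{\langle xy\rangle}\mathbf S_x\cdot\mathbf S_y$ a magnon energy that is constant along the magnetic zone boundary (ZB). Any dispersion along that line is a quantum effect, and tests the magnon picture at the shortest wavelengths. Rønnow *et al.* [1] measured a dispersion of $6\pm1\%$ in the $S=1/2$ compound CFTD, and used finite-size computations to attribute it to the nearest-neighbour model itself.

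Series expansions and quantum Monte Carlo agree on the effect [2], although the nature of the excitation at $(\pi,0)$ is debated [3]. In the $1/S$ expansion the ZB is flat at first order [4], disperses at second order [5], and has been computed to third [6]. That expansion is formal. It assumes a sharp magnon, even though the continuum reaches down to the magnon energy.

Rigorous results are much coarser. Néel order is known for $S\ge1$ [7], and recently for $S=1/2$ [8]. Sum rules and infrared bounds constrain the excitation energies [9], and several aspects of SW theory have been justified for ferromagnets [10]. We know of no earlier result that controls the width of the antiferromagnetic line on the scale of its quantum corrections. Here the line is shown to be sharp on the scale of the ZB dispersion, for all sufficiently large $S$.

Let $\langle\cdot\rangle$ be any infinite-volume limit of the ground states on even tori, which are unique [11]. Energies are in units of $4JS$ unless $J$ is displayed, and $\lambda=1/S$. The structure factor is the positive measure defined by
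$$\langle\mathbf S_x(t)\cdot\mathbf S_0\rangle=\int e^{ik\cdot x-i\omega t}\,\mathcal S(dk,d\omega).$$
Otherwise $\int$ denotes an average over the full Brillouin zone. Put $Q=(\pi,\pi)$ and
$$\gamma=\tfrac12(\cos k_x+\cos k_y),\quad \epsilon=\sqrt{1-\gamma^2},\quad U=\sqrt{\tfrac{1+\epsilon}2},\quad V=\frac{\gamma}{2U},$$
$$c=\tfrac12\int(1-\epsilon)\simeq0.0790,\qquad d=\int\frac{\gamma^2}{2\epsilon}\simeq0.2756,\qquad z=1+c\lambda .$$
For $k_1+k_2+k_3=k$, let $t^+=U_1U_2V_3\gamma_{k_2+k_3}-U_1V_2V_3\gamma_3$, and let $t^-$ be the same expression with $U$ and $V$ exchanged. Let $N^\pm$ be the sum of $U_kt^\pm+V_kt^\mp$ over the six permutations of the $k_i$. The second-order dispersion is
$$E=z\epsilon+\lambda^2e,\qquad e=d^2\epsilon-\Sigma^+-\Sigma^-,\tag{1}$$
$$\Sigma^\pm(k)=\frac1{6\epsilon_k}\int_{k_1}\int_{k_2}\frac{(N^\pm)^2}{\epsilon_1\epsilon_2\epsilon_3\,(\epsilon_1+\epsilon_2+\epsilon_3\mp\epsilon_k)} .$$

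**Theorem.** *There is a $\delta>0$ such that, for every compact set $K$ of wavevectors excluding $0$ and $Q$, and all sufficiently large $S$,*
$$\mathcal S(K\times\mathbb R)=S\int_K\sqrt{\frac{1-\gamma}{1+\gamma}}+O(S^{1-\delta}),\tag{2}$$
$$\mathcal S\{k\in K,\ |\omega-E(k)|>S^{-2-\delta}\}\le S^{1-\delta}.\tag{3}$$

The proof constructs an approximate magnon in the true ground state. We first bound the fluctuations at each length scale, then remove the non-resonant interactions, and finally fix the energy with a sum rule. The tools are Herbst's exponential-moment argument, the domination notation of random matrix theory, and normal forms combined with paraproducts [12]. The decoupling of soft magnons is familiar from SW theory [13].

Let $\sigma_x=\pm1$ be the sublattice sign and $s_x=\sigma_x\mathbf S_x$. Our starting point is Gaussian domination [7]. On the torus, with ground-state energy $E_0$, it states that for every real $h$ and each component $j$,
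$$H-E_0-J\sum_{\langle xy\rangle}(h_x-h_y)(s^j_x-s^j_y)+\frac J2\sum_{\langle xy\rangle}(h_x-h_y)^2\ge0 .$$
Let $A=\sum\phi_xs^j_x$, where $\phi$ is real and $\hat\phi$ is smooth and vanishes near $k=0$. Taking $h$ proportional to the inverse Laplacian of $\phi$ gives, in any state,
$$2J\langle A\rangle^2\le\langle H-E_0\rangle\int|\hat\phi|^2/(1-\gamma).$$

Apply this to the ground state multiplied by $e^{tA}$, which is annihilated by $e^{tA}(H-E_0)e^{-tA}$. The Hermitian part of $e^{tA}He^{-tA}-H$ consists of the transverse part of each bond multiplied by $\cosh[t(\phi_x+\phi_y)]-1$. For $|t|\le1/(2\|\phi\|_\infty)$, the excitation energy of the normalised state is therefore at most $8JS^2t^2\int(1+\gamma)|\hat\phi|^2$. Hence
$$|\partial_t\ln\langle e^{2tA}\rangle|\le4S|t|v^2,\qquad v^4=\int(1+\gamma)|\hat\phi|^2\cdot\int\frac{|\hat\phi|^2}{1-\gamma}.$$
Integrating in $t$ and passing to infinite volume, we obtain for even $p$
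$$\langle A^p\rangle^{1/p}\le C_p\big(\sqrt S\,v+\|\phi\|_\infty\big).\tag{4}$$

This bound allows a Néel state to be selected without a field. A function of $k$ in front of a field will denote convolution with its kernel. Fix a smooth $\Phi$ equal to 1 on $[0,1]$ and to 0 beyond 2. For $r=1,\frac12,\frac14,\dots$ put $\chi_r=\Phi(\epsilon/r)-\Phi(2\epsilon/r)$.

The field $\chi_rs$ has $v^2\lesssim r$, and the part of $\Phi(\epsilon/r)s$ near $Q$ has $v^2\lesssim r^3$. The operators $\Phi(\epsilon/r)s_x$ are uniformly bounded in $r$, and their commutators with local observables tend to zero. They therefore converge strongly to a central vector operator $M$, independent of $x$, and the difference has $p$-th moment $O((Sr)^{p/2})$. Moreover $M$ commutes with the time evolution, which in a ground-state representation belongs to the weak closure of the observables [14].

Let $q(M)$ be the indicator that $M$ points within an angle $S^{-4}$ of axis 3, normalised to unit mean over directions, with $q(0)=1$. Multiplying the ground-state vector by $q(M)^{1/2}$ gives a ground state $\Omega$. Its rotational average is the original state, so it has the same $\mathcal S$.

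The moment bounds also hold in $\Omega$. Indeed, for a vector operator $\mathbf A$, the moment $\langle(\mathbf u\cdot\mathbf A)^p\rangle$ is a non-negative polynomial of degree $p$ in the unit vector $\mathbf u$. It is thus bounded by $C_p$ times its spherical mean, which is unchanged. From now on $\langle\cdot\rangle$ refers to $\Omega$, with $H\ge0$ and $H\Omega=0$.

Define rotated spins $T=(\sigma S^1,S^2,\sigma S^3)$, where superscripts label components, and put $a=(T^1+iT^2)/\sqrt{2S}$ and $n=S-T^3$. Then
$$[a_x,a_y^\dagger]=\delta_{xy}(1-\lambda n_x),\qquad a^\dagger a=n-\tfrac\lambda2n(n-1).$$
The state is invariant under translations of $T$, the lattice point group, and physical rotations about axis 3. The last symmetry makes the one-site density matrix diagonal in $n$, so Jensen's inequality gives
$$\langle[S(S+1)-(T^3)^2]^p\rangle\le2^p\langle(T^1)^{2p}\rangle\lesssim S^p.$$
Since $M^3\ge0$, the event $T^3<-S/2$ has probability $O(S^{-p})$ for every $p$. Together these imply $\langle n^p\rangle\le C_p$.

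The magnon fields are
$$Z^\pm=\tfrac12\big[(1+\gamma)^{-1/2}(a^\dagger+a)\pm(1-\gamma)^{-1/2}(a^\dagger-a)\big],\qquad Z_r^\pm=\chi_rZ^\pm .$$
They satisfy $a^\dagger=UZ^++VZ^-$ and $a=VZ^++UZ^-$.

By a *polynomial* $P$ we mean a sum of products of a bounded number of $a,a^\dagger,n$. Its *weight* $|P|$ is the sum of the moduli of its coefficients, and is always at most a power of $S$. For numbers, $y\prec b$ means $y\le C_\tau S^\tau b$ for every $\tau>0$, and $O_\prec(b)$ denotes an error of such a size. For operators, $Y\prec b$ means
$$\|YP\Omega\|\le C_\tau\big(S^\tau b\|P\Omega\|+S^{-1/\tau}\big)$$
uniformly over polynomials of given degree and weight bound. These bounds multiply. For $r\gtrsim\lambda^3$ we have, along with the adjoint statements,
$$a\prec1,\qquad n\prec1,\qquad Z_r^\pm\prec r^{1/2},\qquad\Phi(\epsilon/r)a\prec r^{1/2}.\tag{5}$$

To see this, let $A$ be $n_x$ or one of the Hermitian linear fields making up the last two operators, and let $b$ be the claimed bound. Then $\langle A^p\rangle^{1/p}\lesssim b$. For $Z_r^\pm$ this is Eq. (4) with $\hat\phi=\chi_r(1+\gamma)^{-1/2}$, for which $v^2\lesssim r$ and $\|\phi\|_\infty\lesssim r$. Commuting $A$ with a monomial in the spins preserves the degree and multiplies the weight by $O(b)$. Moving $A^p$ to the right thus gives $\|A^pP\Omega\|\le C_pS^\mu b^p$, with $\mu$ independent of $p$. Splitting the spectrum of $A$ at $S^\tau b$ and taking $p$ large proves the claim. The bound on $a$ follows from that on $n$.

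The exact equation of motion is
$$[H,a^\dagger]=a^\dagger-\gamma a-\lambda F,\qquad F_x=\tfrac14\sum_{y\sim x}(a_x^\dagger n_y-n_xa_y).\tag{6}$$
With $\tilde F=F+c(a^\dagger-\gamma a)$ it becomes
$$[H,Z^+]=z\epsilon Z^+-\lambda G,\qquad G=\frac{U\tilde F+V\tilde F^\dagger}{\epsilon}=\frac{\tilde F+\tilde F^\dagger}{2\sqrt{1-\gamma}}+\frac{\tilde F-\tilde F^\dagger}{2\sqrt{1+\gamma}} .\tag{7}$$
The combination $\tilde F+\tilde F^\dagger$ is a sum of bond terms odd under $x\leftrightarrow y$, and so carries a factor vanishing at $k=0$. Likewise $\tilde F-\tilde F^\dagger$ is a sum of even bond terms and carries a factor vanishing at $Q$. Consequently $G_r=\chi_rG$ has weight $O(1)$.

On vectors, $\epsilon$ acts as a function of the total momentum and commutes with $H\ge0$. The adjoint of Eq. (7) therefore yields
$$(H+z\epsilon)Z_r^-\Omega=\lambda G_r^\dagger\Omega,\qquad\|Z_r^-\Omega\|\prec\lambda/r .\tag{8}$$

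Let $P^\circ$ be obtained from $P$ by treating $a$ as a canonical boson with $n=a^\dagger a$. Let $|0\rangle$ be the SW vacuum, annihilated by $Z^-$. Then
$$|\langle P\rangle-\langle0|P^\circ|0\rangle|\prec\lambda^{1/3}|P|,\qquad\|P\Omega\|\prec\|P^\circ|0\rangle\|+\lambda^{1/6}|P| .\tag{9}$$
For the first bound, replace $n$ by $a^\dagger a$ and split the last factor of a monomial at $r\simeq\lambda^{2/3}$. Its soft part contributes $O_\prec(\lambda^{1/3})$ by Eq. (5), and so does its $Z^-$ part by Eq. (8). Its $Z^+$ part is commuted to the far left, where Eq. (8) applies again. Each commutator equals the SW contraction, up to $O(\lambda^{2/3})$, times $1-\lambda n$. This is Wick's recursion. The second bound follows by taking $P^\dagger P$.

In $|0\rangle$, the contractions within a site or bond are $\langle a_x^\dagger a_x\rangle=n_0=d-c$ and $\langle a_xa_y\rangle=d$, while $\langle a_xa_x\rangle$ and $\langle a_x^\dagger a_y\rangle$ vanish. Those of $F^\circ$ sum to $-c(a^\dagger-\gamma a)$, so $\tilde F^\circ$ is normal ordered. Thus $G_r^\circ|0\rangle$ is a three-magnon state. Its norm is $O(r)$, because $1/\epsilon\in L^{3/2}$ has a bounded triple convolution. The same holds for the adjoint, and so
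$$\|G_r\Omega\|,\ \|G_r^\dagger\Omega\|\prec r+\lambda^{1/6}.\tag{10}$$

We also need the kinematic stability of a magnon. Let $u\in\mathbb C^4$ be the uniform unit vector indexed by the neighbours $y$ of the origin, and let $R_k=\mathrm{diag}(e^{ik\cdot y})$. Then $R_ku=\gamma_ku+u'$ with $\|u'\|=\epsilon_k$, which is the distance from $R_ku$ to the line $\mathbb Cu$. Applying $R_{k'}$ gives $\epsilon_{k+k'}\le\epsilon_k+|\gamma_k|\epsilon_{k'}$. By iteration, for $k=\sum k_i$,
$$\sum_i\epsilon_i-\epsilon_k\ge(1-|\gamma_1|)\sum_{i\ge2}\epsilon_i .\tag{11}$$

Now fix a smooth real even function $f$ that equals 1 near $K$ and vanishes near $0$ and $Q$. A subscript $f$ denotes multiplication by $f$. Put $\rho=\lambda^{4\delta}$, and call a quantity *moderate* if it is bounded by a power of $1/\rho$ whose exponent is independent of $\delta$. Only finitely many exponents occur below. We can therefore choose $\delta$ so that every error of the form $\lambda^{1/6}\times$ moderate is smaller than $\rho^2$.

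Let $W$ be a polynomial of moderate weight, odd in $a$ and $a^\dagger$, with total momentum in the support of $f$. Then there are a polynomial $X'$ and a function $w(k)$, both with kernels of moderate weight, such that
$$(H-z\epsilon)X'\Omega=W\Omega-wZ^+\Omega+O_\prec(\rho^2).\tag{12}$$
To construct them, expand $W^\circ|0\rangle$ in magnon states and let $w$ be the one-magnon amplitude. In the other amplitudes, smoothly discard magnons with $\epsilon<\eta$. This costs $\eta^{1/2}\times$ moderate, which is below $\rho^2$ when $\eta$ is a high power of $\rho$. Divide what remains by $\sum\epsilon_i-\epsilon_k$. This is $\gtrsim\eta$ by Eq. (11), with the most energetic magnon labelled 1. The resulting amplitudes define $X'$, and Eq. (9) transfers the boson identity to $\Omega$.

With denominators $\sum\epsilon_i+\epsilon_k$, the same construction solves $(H+z\epsilon)X_r^-\Omega=G_r^\dagger\Omega+O_\prec(\rho^2)$. Comparison with Eq. (8) gives
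$$Z_r^-\Omega=\lambda X_r^-\Omega+O_\prec(\lambda\rho),\qquad r\gtrsim\rho ,\tag{13}$$
where $X_r^-$ has moderate weight.

This crude method suffices for terms of order $\lambda^2$. The first-order term $\lambda G_f$ must be treated at all scales. In $G_f$, replace $n$ by $a^\dagger a$ and symmetrise the order of the three factors. This produces a linear term, plus $\lambda$ times a polynomial of bounded weight. Next expand each factor in the $Z_r^\pm$ with $r\ge\lambda^3$. Terms containing the leftover soft field are $\prec\lambda^{3/2}$.

There remain $O(\ln^3S)$ symmetrised products
$$Z^{\nu_1}_{r_1}(k_1)\,Z^{\nu_2}_{r_2}(k_2)\,Z^{\nu_3}_{r_3}(k_3),\qquad r_1\ge r_2\ge r_3,\quad\nu_i=\pm,$$
integrated against vertices $N(k_1,k_2,k_3)$. Since the total momentum $k$ lies in the support of $f$, we have $r_1\gtrsim1$. Say that a vertex has *size* $b$ if its derivatives of order $l_i$ in $k_i$ are $O(b\prod r_i^{-l_i})$. Integration by parts shows that such a term is a superposition of products of three $Z_r$ at fixed sites, with coefficients whose moduli sum to $O(b)$.

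Every $N$ has size 1, and **if $\nu_1=+$ it has size $r_2$**. Since $N$ is a smooth function of the $k_i$ and $\epsilon_i$, it is enough to check that it vanishes for $k_2,k_3\in\{0,Q\}$. These two legs then form a rigid tilt, $a_x=\alpha_x=\xi+i\sigma_x\xi'$. Add the perturbation $(a,a^\dagger)=(V_1,U_1)Z$ for leg 1. The parts of $F$ and $F^\dagger$ linear in $Z$ are
$$\epsilon_1V_1\bar\alpha^2Z\qquad\text{and}\qquad-\epsilon_1U_1\alpha^2Z .$$
They cancel in $U_kF+V_kF^\dagger$, both for the uniform part of $\alpha^2$, where $k=k_1$, and for the staggered part, where $k=k_1+Q$ and $V_k=-V_1$.

We sort and reorder the terms as in Table I. In class A, the energy mismatch $D=\epsilon_1+\epsilon_2+\nu_3\epsilon_3-\epsilon_k$ has size $r_2$. By Eq. (11) it is also $\gtrsim r_2$, provided the constant $\theta$ is small. Hence $N/D$ has size 1.

| Class | Condition | Order of the legs |
|---|---|---|
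| A | $\nu_1=\nu_2=+$, and either $\nu_3=+$ or $r_3\le\theta r_2$ | 1, 2, 3 |
| B | $\nu_1=-$ | leg 1 last; legs 2 and 3 left symmetrised |
| C | all others | leg 1 first; a $Z^-$ of scale above $\theta r_2$ last |

TABLE I. The cubic terms. An annihilator much softer than the other legs is placed in class A, because Eq. (8) is too weak to control it.

The kernel of $Z_r^\pm$ has supremum $O(r)$ and weight $O(1/r)$. The commutator of legs $i<j$ is thus a number plus $\lambda$ times a superposition of $n$'s of weight $O(r_j/r_i)$. Legs 2 and 3 are exchanged only when $N$ has size $r_2$. The operator-valued commutator terms are therefore all $\prec\lambda r_3^{1/2}$.

The numerical commutators include every Wick contraction that leaves a $Z^+$. Since $G^\circ$ is normal ordered, the term linear in $Z^+$ cancels, up to $O(\lambda^3)$ from the omitted soft modes. A term linear in $Z^-$ may remain, with weight $\prec1$ and momentum in the support of $f$.

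Let $X\prec1$ be the sum of the class A terms with $N$ replaced by $N/(zD)$. By Eq. (7), these terms cancel in $(H-z\epsilon)(Z_f^++\lambda X)\Omega$. What is left of each class is bounded as follows.

- In class A, one $Z$ is replaced by $\lambda G$ or $\lambda G^\dagger$. This contributes $O_\prec(\lambda^2(r_3^{1/2}+\lambda^{1/6}))$, by Eq. (5) if the leg is 1 or 2, and by Eq. (10) if it is 3.
- In class B, the last leg acts on $\Omega$ and gives a factor $\lambda$ by Eq. (8). The contribution is $O_\prec(\lambda^2r_3^{1/2})$.
- In class C, the last leg gives $\lambda/r_2$, the vertex gives $r_2$, and the other of legs 2 and 3 gives $r_3^{1/2}$. The contribution is again $O_\prec(\lambda^2r_3^{1/2})$.

All terms with $r_3<\rho$ thus sum to $O_\prec(\lambda^2\rho^{1/2})$. The others have moderate weight. Apply Eq. (13) to the last leg in classes B and C, and to the linear $Z^-$ term. The whole residual is then $\lambda^2W\Omega+O_\prec(\lambda^2\rho^{1/2})$, with $W$ as in Eq. (12). The vector $\Psi=(Z_f^++\lambda X-\lambda^2X')\Omega$ consequently obeys
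$$(H-z\epsilon)\Psi=\lambda^2wZ^+\Omega+O_\prec(\lambda^2\rho^{1/2}),\qquad\Psi=Z_f^+\Omega+O_\prec(\lambda).\tag{14}$$
All kernels are real and can be taken inversion symmetric, so $w$ is real and even.

It remains to identify $w$, for which we use a commutator sum rule of the kind employed by Stringari [9]. For neighbours $x,y$ put
$$m=1-\lambda\langle n\rangle,\qquad\Delta=\langle a_xa_y\rangle,\qquad\beta=\langle(1-\lambda n_x)(1-\lambda n_y)\rangle+\lambda\Delta .$$
Here $\Delta$ is real because $\langle[H,n_x]\rangle=0$, and $\langle a_x^\dagger a_y\rangle=0$ by rotational symmetry. By Eq. (6), the expected commutators of $a$ and $a^\dagger$ with $[H,a^\dagger]$ are exactly $\beta$ times their linear SW values. For real even $g$ supported where $f=1$, this gives
$$(\beta-zm)\int g=\langle Z_g^+\Omega,(H-z\epsilon)Z_f^+\Omega\rangle+\langle Z_g^-\Omega,(H+z\epsilon)Z_f^-\Omega\rangle.\tag{15}$$

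To evaluate the left side, note that $\epsilon Z^-=Ua-Va^\dagger$. Summing Eq. (8) over scales, with Eq. (5) for the soft remainder, gives $\|\epsilon Z^-\Omega\|\prec\lambda$. Expanding the square, with $U^2+V^2=1$, $2UV=\gamma$ and $\int V^2=c$, we find
$$\langle a^\dagger a\rangle+cm-\Delta=O_\prec(\lambda^2).$$
Substitution into $\beta$, followed by Eq. (9), yields
$$\beta-zm=\lambda^2\big\langle n_xn_y-\tfrac12n_x(n_x-1)\big\rangle+O_\prec(\lambda^3)=\lambda^2d^2+O_\prec(\lambda^{7/3}),$$
since the two Wick averages are $n_0^2+d^2$ and $n_0^2$.

On the right of Eq. (15), write $Z_f^+\Omega=\Psi-\lambda X\Omega+\lambda^2X'\Omega$, and use Eqs. (7), (8), (13) and (14). To leading order the result is
$$\lambda^2\big[\langle Z_g^+\Omega,wZ^+\Omega\rangle+\langle G_g\Omega,X\Omega\rangle+\langle G_g^\dagger\Omega,X_f^-\Omega\rangle\big].$$
Here $X_f^-$ is the sum of the $fX_r^-$. The part of $X$ with $r_3<\rho$ is $\prec\rho^{1/2}$ and can be dropped.

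For $g$ of moderate weight, Eq. (9) now evaluates each product in the SW vacuum. The three-magnon amplitudes of $G$ and $G^\dagger$ are $N^\pm/\epsilon_k$, so the products are $\int gw/\epsilon$, $\int g\Sigma^+/\epsilon$ and $\int g\Sigma^-/\epsilon$. By Eq. (9) also, $Z_g^+\Omega$, $G_g\Omega$ and $G_g^\dagger\Omega$ have norms $\prec\|g\|_2+\rho^2$. Collecting the errors,
$$\Big|\int g\,(w-e)/\epsilon\Big|\prec\rho^{1/2}\|g\|_2+\rho .\tag{16}$$

The functions $\Sigma^\pm$ are smooth away from $0$ and $Q$. Indeed, at fixed $k_2,k_3$ the vertex estimates bound each dyadic piece, and each of its $k$ derivatives, by $O(r_2r_3)$, which is summable. We may thus take $g=f_0^2\,\epsilon\,(w-e)$, where $f_0$ is smooth and even, equals 1 on $K$, and is supported where $f=1$. Equation (16) gives $\|f_0(w-e)\|_2\prec\rho^{1/2}$. With Eqs. (9) and (14), we conclude that
$$\|1_K\,(H-E)\Psi\|\prec\lambda^2\rho^{1/2}=\lambda^{2+2\delta}.$$
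By Chebyshev's inequality, the spectral weight of $\Psi$ with $k\in K$ and $|\omega-E(k)|>\lambda^{2+\delta}$ is $\prec\lambda^{2\delta}$.

Finally, the two transverse components of $\mathcal S$ are equal, and their sum is $S$ times the spectral measure of $(a^\dagger-a)\Omega$. On $K$ this vector is
$$\sqrt{1-\gamma}\,(Z_f^+-Z_f^-)\Omega=\sqrt{1-\gamma}\,\Psi+O_\prec(\lambda).$$
The longitudinal component has weight at most $\langle n^2\rangle=O(1)$ on $K$. This proves Eq. (3). The momentum distributions of $Z_f^+\Omega$ and $Z_f^-\Omega$ differ by the commutator density $mf^2/\epsilon$, and $\|Z_f^-\Omega\|\prec\lambda$. This proves Eq. (2) and completes the proof.

Along the ZB, the variation of $e$ is that of the formal expansion. There $\gamma=V=0$, and passing to Holstein–Primakoff bosons subtracts $[H_0,\Theta]-\Theta$ from $F$. Here $H_0$ is the linear SW Hamiltonian and $\Theta=a^\dagger a^\dagger a/4$. This changes $\Sigma^++\Sigma^-$ only by equal-time commutators involving a site and its neighbours, which depend on $k$ only through $\gamma$. The remaining second-order term of Ref. [5], from contracting the six-boson vertex, also depends only on $\gamma$.

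The integrals have been evaluated numerically in Refs. [5,6], with consistent results. Table I of Ref. [6] gives coefficients of $(2S)^{-2}$ equal to $0.03805$ at $(\pi/2,\pi/2)$ and $0.02134$ at $(\pi,0)$. In physical units,
$$E(\pi/2,\pi/2)-E(\pi,0)\simeq0.0167\,J/S .\tag{17}$$
The number in Eq. (17), including its sign, is taken from that quadrature, while the theorem does not use it. Since $e$ is smooth, a nearly equal difference separates wavevectors with the same $\gamma$ close to these two points. The ratio of the window in Eq. (3) to this difference tends to zero as $S\to\infty$.

In summary, the isotropic square-lattice antiferromagnet at large spin has a magnon line that carries asymptotically all the intensity away from the Goldstone points. Its position is given by second-order SW theory, and its width is smaller than the second-order correction. The ZB dispersion that Ref. [1] inferred from measurements and finite lattices is thus a resolved feature of the infinite nearest-neighbour model at large $S$. We have not estimated how large $S$ must be, and the theorem does not cover $S=1/2$, nonzero temperature, or the existence of an exact pole.

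---

[1] H. M. Rønnow *et al.*, Phys. Rev. Lett. **87**, 037202 (2001).

[2] R. R. P. Singh and M. P. Gelfand, Phys. Rev. B **52**, R15695 (1995); O. F. Syljuåsen and H. M. Rønnow, cond-mat/0003350; A. W. Sandvik and R. R. P. Singh, Phys. Rev. Lett. **86**, 528 (2001).

[3] B. Dalla Piazza *et al.*, Nat. Phys. **11**, 62 (2015); H. Shao *et al.*, Phys. Rev. X **7**, 041072 (2017); M. Powalski, K. P. Schmidt and G. S. Uhrig, arXiv:1701.04730; R. Verresen, F. Pollmann and R. Moessner, arXiv:1807.02399.

[4] T. Oguchi, Phys. Rev. **117**, 117 (1960).

[5] J. Igarashi and T. Nagao, Phys. Rev. B **72**, 014403 (2005), and references therein.

[6] A. V. Syromyatnikov, arXiv:1005.1568.

[7] F. J. Dyson, E. H. Lieb and B. Simon, J. Stat. Phys. **18**, 335 (1978); E. J. Neves and J. F. Perez, Phys. Lett. A **114**, 331 (1986); T. Kennedy, E. H. Lieb and B. S. Shastry, J. Stat. Phys. **53**, 1019 (1988).

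[8] N. Chadha, T. Wang, P. A. Nosov, M. G. Scheer and E. Khalaf, arXiv:2611.03241.

[9] S. Stringari, cond-mat/9311020; T. Momoi, cond-mat/9406077; T. Koma, arXiv:2105.04970.

[10] T. Michoel and B. Nachtergaele, math-ph/0310027; N. Benedikter, arXiv:1604.02548; M. Kwaśnicki, M. Napiórkowski, S. Petrat and M. Pietruszka, arXiv:2610.17883.

[11] E. Lieb and D. Mattis, J. Math. Phys. **3**, 749 (1962).

[12] M. Ledoux, *The Concentration of Measure Phenomenon* (AMS, 2001); L. Erdős, A. Knowles and H.-T. Yau, Ann. Henri Poincaré **14**, 1837 (2013); J. Shatah, Commun. Pure Appl. Math. **38**, 685 (1985); J.-M. Bony, Ann. Sci. Éc. Norm. Supér. **14**, 209 (1981).

[13] A. B. Harris, D. Kumar, B. I. Halperin and P. C. Hohenberg, Phys. Rev. B **3**, 961 (1971).

[14] O. Bratteli and D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2* (Springer, 1997), Proposition 5.3.19.
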